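\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\def\bR{\mathbb{R}}
\def\bZ{\mathbb{Z}}
\def\bC{\mathbb{C}}
\def\bL{\mathbb{L}}
\def\bP{\mathbb{P}}
\def\cF{\mathcal{F}}
\def\cN{\mathcal{N}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cV{\mathcal{V}}
\def\cW{\mathcal{W}}
\def\cP{\mathcal{P}}
\def\cC{\mathcal{C}}
\def\fB{\mathfrak{B}}
\def\fK{\mathfrak{K}}
\def\bu{\mathbf{u}}
\def\br{\mathbf{r}}
\def\ph{\varphi}
\def\eps{\varepsilon}
\def\tr{\operatorname{tr}}
\def\re{\operatorname{Re}}
\def\im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title{Persistent Currents in Dilute Bose Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the many-body Schr\"odinger evolution of a dilute Bose gas in a three-dimensional ring, with an external potential that destroys conservation of momentum. We prove that the circulation of the gas is a well-defined integer, that stirring changes it, and that it is conserved for exponentially long times. In the Gross-Pitaevskii regime, these times are exponential in the number of particles. The result is uniform in the volume. It therefore also holds in the thermodynamic limit, at fixed small density and at zero or fixed small temperature, where it yields states of non-zero circulation whose lifetime is exponential in the width of the ring. The main step is a Peierls estimate for vortex lines in the interacting gas.
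\end{abstract}

\section{Introduction and Main Results}

We consider bosons in the ring $\Lambda=\bR^3/(L_1\bZ\times L\bZ\times L\bZ)$, with integer circumference $L_1$ and integer width $L\le L_1$. The Hamilton operator acts on the bosonic Fock space $\cF$ over $L^2(\Lambda)$. On the sector with $N$ particles it is
\begin{equation}\label{eq:H}
H=\sum_{j=1}^N\big[-\Delta_{x_j}+W(x_j)-1\big]+\sum_{i<j}^N n^2V(n(x_i-x_j)).
\end{equation}
Throughout the paper, $V\in L^2(\bR^3)$ is non-negative, even, compactly supported, and bounded below by a positive constant near the origin. The external potential $W$ is any real measurable function with $|W|\le1/2$. It describes obstacles or disorder, which may fill the whole ring. We write $E_0$ for the ground state energy of $H$ on $\cF$, and $\rho_\beta=e^{-\beta H}/\tr e^{-\beta H}$ for the Gibbs state.

Up to a change of units, (\ref{eq:H}) describes particles with the unscaled interaction $V$ and with chemical potential $\mu=n^{-2}$, on the torus $n\Lambda$. Our unit of length is the healing length, and our unit of energy is $\mu$. In equilibrium with $\beta\ge2$, the number of particles is of order $n|\Lambda|$, so that the density in microscopic units is of order $n^{-2}$. If $\Lambda$ is fixed and $n\to\infty$, we are in the \emph{Gross-Pitaevskii regime}. If $n$ is fixed and $L\to\infty$, with $L_1/L$ fixed, we are in the \emph{thermodynamic limit} of a dilute gas.

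In the Gross-Pitaevskii regime, Brennecke and Schlein \cite{BS} proved that the evolution preserves Bose-Einstein condensation, with a bound of the form $N^{-1}\exp(c\exp(c|t|))$ on the depletion. This bound is informative up to times of order $\log\log N$. The most characteristic dynamical property of a condensate concerns far longer times. Once the gas circulates around a ring, it keeps doing so in spite of obstacles \cite{Leg,Ryu}. The accepted explanation \cite{Io,LF} is that the circulation is quantized, and that it can change only if a vortex line crosses the ring. Our goal is to derive this from the Schr\"odinger equation.

To define the circulation, we need a phase. Let $\bL=\bZ^3/(L_1\bZ\times L\bZ\times L\bZ)$. Fix $f\in C_c^\infty((-1/2,1/2)^3)$ with $f\ge0$ and $\|f\|_2=1$, and set $f_x=f(\cdot-x)$ for $x\in\bL$. The annihilation operators $a(f_x)$ give the matter field, averaged over a healing length. The standard way to measure them jointly is to add, for each site, an auxiliary oscillator $b_x$ in its vacuum. The operators
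\[ Z_x=a(f_x)+b_x^*,\qquad x\in\bL, \]
are normal and commute. Their joint law in a state $\omega$ on $\cF$ is the Husimi distribution, which we denote by $\bP_\omega$.

Given an outcome $z\in\bC^{\bL}$, let $\alpha(e)\in(-\pi,\pi]$ be the increment of $\arg z$ along the positively oriented edge $e$ (with $\arg0=0$). We regard $\alpha$ as a $1$-cochain. The vorticity $\sigma=d\alpha/2\pi$ is a closed, integer $2$-cochain. A \emph{vortex ring} is a connected component $R$ of its support, where two plaquettes are adjacent if they are faces of a common cube. The restriction $\sigma_R$ of $\sigma$ to $R$ is again closed. Suppose that all vortex rings have diameter at most $L/4$ (distances on $\bL$ are measured in the maximum norm). Then each $\sigma_R$ has a local primitive $k[\sigma_R]$; see Section \ref{sec:fock}. We define the \emph{circulation} by
\begin{equation}\label{eq:w}
w(z)=\sum_{e\in\gamma}\Big(\frac{\alpha(e)}{2\pi}-\sum_Rk[\sigma_R](e)\Big)\in\bZ,\qquad \gamma=\{x_2=x_3=0\}.
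\end{equation}
This is the winding number of the phase along $\gamma$, corrected for the small vortex rings that $\gamma$ threads. The cochain in brackets is closed, so any loop homotopic to $\gamma$ gives the same value. If there is a larger vortex ring, $w$ is undefined.

For $\kappa\ge0$, we call a density matrix $\omega$ \emph{$\kappa$-admissible} if
\begin{itemize}
\item[a)] $\omega\le e^\kappa\rho_\beta$ for some $\beta\ge2$, or
\item[b)] $\omega$ is supported in the spectral subspace $\{H\le E_0+\kappa\}$.
\end{itemize}
Both properties are preserved by the evolution $\omega_t=e^{-iHt}\omega e^{iHt}$. We stir the gas with the unitary operators
\[ U_m=\exp\Big(iq\sum_j(x_j)_1\Big),\qquad q=2\pi m/L_1,\quad m\in\bZ. \]
In the following theorems, the constants $C,c>0$ depend only on $V$ and $f$.

\begin{theorem}\label{thm:cons}
There are $C,c>0$ with the following property. Let $n\ge C$ and $L_1\ge L\ge C$, and let $\omega$ be $cnL$-admissible. Then, for all $S\subset\bZ$, $t\in\bR$ and $|m|\le cL_1$,
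\begin{align}
\bP_\omega(w\text{ is undefined})&\le|\Lambda|^6e^{-cnL},\label{eq:def}\\
\big|\bP_{U_m\omega U_m^*}(w-m\in S)-\bP_\omega(w\in S)\big|&\le|\Lambda|^6e^{-cnL},\label{eq:shift}\\
\big|\bP_{\omega_t}(w\in S)-\bP_\omega(w\in S)\big|&\le(1+|t|)\,|\Lambda|^6e^{-cnL}.\label{eq:cons}
\end{align}
\end{theorem}

The next theorem provides thermal states with sharp, and distinct, values of the circulation.

\begin{theorem}\label{thm:exist}
There are $C,c>0$ with the following property. Let $n,L\ge C$ and $\beta\ge2$, and let $M\ge1$ be an integer with $\beta M^2L\le cL_1$. Then there exist $w_0\in\bZ$ and density matrices $\omega^{(m)}\le e^{nL}\rho_\beta$, for $m=-M,\dots,M$, such that
\begin{equation}\label{eq:exist}
\bP_{\omega^{(m)}_t}\big(w=w_0+m\big)\ge1-(1+|t|)\,|\Lambda|^Ce^{-cnL}\qquad\text{for all }t\in\bR.
\end{equation}
\end{theorem}

At zero temperature, we follow the evolution of a stirred ground state. Let $\Psi_0$ be a normalized, non-negative ground state of $H$ with a fixed number of particles.

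\begin{theorem}\label{thm:gs}
There are $C,c>0$ with the following property. Let $n\ge C$, $L_1\ge L\ge C$, $W\in C^2(\Lambda)$ and $m^2L\le cL_1$. Then $\Phi_t=e^{-iHt}U_m\Psi_0$ satisfies, for all $S\subset\bZ$ and $t\in\bR$,
\[ \big|\bP_{\Phi_t}(w-m\in S)-\bP_{\Psi_0}(w\in S)\big|\le\frac{C\|\partial_1^2W\|_\infty^{1/4}}{(nL)^{1/2}}+(2+|t|)\,|\Lambda|^6e^{-cnL}. \]
The law of $w$ under $\bP_{\Psi_0}$ is symmetric about zero. If $\Lambda$ is fixed, $\bP_{\Psi_0}(w=0)\to1$ exponentially fast as $n\to\infty$.
\end{theorem}

{\it Remarks:}
\begin{itemize}
\item[1)] Fix $V$, a large $n$, $\beta\ge2$, $M$, and a large aspect ratio $L_1/L$, and let $L\to\infty$. Interaction, chemical potential and temperature are then all independent of the volume. Theorem \ref{thm:exist} gives $2M+1$ states with different circulations, each of which survives up to times $e^{cnL/2}$. Here $nL$ is the width of the ring in microscopic units. The free energies of these states exceed the equilibrium value by at most $nL/\beta$, which is negligible compared with the volume.
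\item[2)] In the Gross-Pitaevskii regime, $N$ is of order $n$. For fixed $W$, Theorem \ref{thm:gs} then says that the stirred condensate has circulation $m$, with probability tending to one, up to times $e^{c'N}$, with $c'>0$ depending on $\Lambda$.
\item[3)] The theorems concern the quantized circulation. We do not prove a lower bound on the mass current or on the superfluid density. In the thermodynamic limit, we also do not prove that the equilibrium value $w_0$ is zero, as one expects. In any case, at least $2M$ of the states in Theorem \ref{thm:exist} have non-zero circulation. Hard cores are not covered.
\end{itemize}

The time-dependent Gross-Pitaevskii equation was derived in \cite{ESY}, and with rates in \cite{P,BDS,BS}; a norm approximation was obtained in \cite{COS}. For mean-field interactions, better control in time is available when the gas disperses \cite{DL,BBM}, and large volumes at high density were considered on bounded time intervals in \cite{FK,Fe}. Exponential bounds on the number of excitations of a condensate were proved in \cite{MP,NR}.

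The closest result on superfluidity is \cite{LSY}. It shows that, in the Gross-Pitaevskii limit, the ground state responds to a slow rotation like a perfect superfluid. This is an equilibrium property, and it is distinct from the metastability of currents \cite{Leg}. Linear excitation spectra, as required by Landau's criterion, have been established in scaling limits \cite{Se,BBCS}; see \cite{CDZ} for the corresponding conjectures in infinite volume. Proofs of Bose-Einstein condensation in the thermodynamic limit appeared recently in \cite{OA}. They concern equilibrium states, and we do not use them. For the classical Ginzburg-Landau functional, permanent currents and topological sectors were studied in \cite{RS,Al}. To our knowledge, the persistence of circulation has not been derived before from the many-body dynamics of a Bose gas, in either of the two regimes above.

Let us describe the proof. The argument of Section \ref{sec:main} is of bottleneck type, as in \cite{YL,RPBK} for quantum spin systems. To change $w$, the gas has to pass through configurations with a vortex ring of size $L$, and it is enough to show that these have probability $e^{-cnL}$. For large spins, Peierls estimates on coherent-state events follow from reflection positivity \cite{BCS}, which is not available here. Asymptotic formulas for the free energy do not help either. Their errors are proportional to the volume, while the barrier is only of order $nL$.

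We therefore never compute the free energy. Instead, we compare a state having defects on a set $\Gamma\subset\bL$ with competitors that are modified only near $\Gamma$. This meets a topological obstruction, because a piece of a vortex line cannot be removed locally. We avoid the obstruction by allowing the competitor to use a local magnetic field. By the diamagnetic inequality \cite{Si1}, this cannot lower the equilibrium free energy of bosons. In Section \ref{sec:local} we show that a magnetic field, combined with a local shift of the matter field, gains an energy of order $n$ at every defect. In Section \ref{sec:prob} we convert this gain into a probability $e^{-cn|\Gamma|}$, by a version of the Combes-Thomas method \cite{CT} in Schatten norms.

\section{Fock Space and Circulation}\label{sec:fock}

We write $a_y,a_y^*$ for the usual operator valued distributions, $\cN(B)=\int_Ba_y^*a_y\,dy$ and $\cN=\cN(\Lambda)$. With $V_n=n^2V(n\,\cdot)$,
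\[ H=\cK+\cV+\int(W(y)-1)a_y^*a_y\,dy, \]
\[ \cK=\int\nabla a_y^*\nabla a_y\,dy,\qquad\cV=\frac12\iint V_n(y-y')a_y^*a_{y'}^*a_{y'}a_y\,dy\,dy'. \]
We set $V_0=\int V=n\int V_n$. We always take $n$ and $L$ large; in particular, $V_n$ has range less than $1/2$. Expectations are denoted by $\langle\cdot\rangle_\omega$. Constants $C,c>0$ may change from line to line, and never depend on $n,\Lambda,W,\beta$ or on the state.

The first lemma is a crude form of the cell method of \cite{LY}.

\begin{lemma}\label{lm:stab}
For a unit cube $\Box\subset\Lambda$,
\[ \int_\Box\nabla a_y^*\nabla a_y\,dy+\frac12\int_\Box\int_\Box V_n(y-y')a_y^*a_{y'}^*a_{y'}a_y\,dy\,dy'\ge\frac cn\big(\cN(\Box)^2-1\big). \]
\end{lemma}

\begin{proof}
It is enough to consider $N\ge2$ particles in $\Box$, with Neumann boundary conditions. Let $V\ge c$ on the ball of radius $r$, and let $l_0=\lceil2n/r\rceil$. If $N\ge2l_0^3$, divide $\Box$ into $l_0^3$ equal cubes. At least $N^2/(4l_0^3)$ pairs of particles share a cube, and each of these pairs contributes $cn^2$.

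Otherwise, divide $\Box$ into $l^3$ equal cubes, with $l=\lfloor(N/2)^{1/3}\rfloor\le l_0$. Let $\Box'$ be one of them, let $y\in\Box'$, and let $B\subset\Box'$ be a cube of side $1/l_0$ containing $y$. If $\psi\in H^1(\Box')$ has mean $\bar\psi$, then $\|\psi-\bar\psi\|_6\le C\|\nabla\psi\|_2$. H\"older's inequality, on $B$ and on $\Box'$, gives
\[ l^3\|\psi\|_2^2\le Cl_0^3\int_B|\psi|^2+Cl_0\|\nabla\psi\|_2^2\le Cn\int_{\Box'}\big(|\nabla\psi|^2+V_n(\cdot-y)|\psi|^2\big). \]
For any distribution of the particles among the cubes, we can form $(N-l^3)/2\ge N/4$ disjoint pairs that share a cube. Each of them contributes at least $cl^3/n\ge cN/n$.
\end{proof}

It follows that the form domain of $H$ is that of $\cK+\cV+\cN^2$, and that $e^{-\beta H}$ is trace class. We call a state \emph{finite} if $\langle\cK+\cV+\cN^2\rangle_\omega<\infty$.

The Husimi distribution can be defined in the same way for any finite orthonormal family $e_1,\dots,e_J$. Let $\iota\Psi=\Psi\otimes\Omega$, with $\Omega$ the vacuum of the auxiliary oscillators. For a bounded function $g$ on $\bC^J$ we set $Q(g)=\iota^*g(Z)\iota$. Then $\bP_\omega(E)=\langle Q(1_E)\rangle_\omega$, and $Q(g)$ commutes with $\cN$ if $g$ is invariant under a common phase rotation. We use two standard properties. First, the distributions for different families are consistent: for an orthonormal family $e'_i=\sum_jc_{ij}e_j$, the outcomes have the law of $\sum_j\bar c_{ij}z_j$. Second, for $\zeta\in\bC^J$ let
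\[ \cN_\zeta=\sum_j\big(a(e_j)-\sqrt n\zeta_j\big)^*\big(a(e_j)-\sqrt n\zeta_j\big). \]
Then, for all $s>-1$,
\begin{equation}\label{eq:gauss}
\int e^{-s|z-\sqrt n\zeta|^2}d\bP_\omega(z)=(1+s)^{-J}\big\langle(1+s)^{-\cN_\zeta}\big\rangle_\omega .
\end{equation}

Next, we specify the primitives in (\ref{eq:w}). Let $\sigma'$ be a closed, integer $2$-cochain whose support has diameter at most $L/4$. It lifts to a finitely supported closed cochain on $\bZ^3$. The compactly supported cohomology of $\bR^3$ vanishes in degrees one and two. The lift therefore has a finitely supported integer primitive, which is unique up to the coboundary of a finitely supported function. We let $k[\sigma']$ be the periodization of this primitive. Its sum along $\gamma$ does not depend on the choices made, and it is additive for cochains supported in a common set of diameter at most $L/4$. By Stokes' formula, this sum is bounded by $\|\sigma'\|_{\ell^1}$. Since $|\sigma|\le2$, we have
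\begin{equation}\label{eq:wbd} |w|\le7|\Lambda|. \end{equation}

Let $0<\vartheta\le\pi/8$ and $\tau>0$. A site $x$ is \emph{good} for $z$ if $|z_x|\ge\tau\sqrt n$ and if, for each of its six neighbours $y$, we have $z_y\ne0$ and $|\arg(z_y/z_x)|\le\vartheta$. Otherwise it is \emph{bad}. We use $\vartheta=\pi/8$, except in the last paragraph of the paper; the value of $\tau$ will be fixed in Lemma \ref{lm:local}. A \emph{cluster} of a set $\fB\subset\bL$ is a connected component, where sites at distance one are adjacent.

\begin{lemma}\label{lm:top}
Suppose that all clusters of $\fB\subset\bL$ have diameter at most $L/8$. Let $z,z'\in\bC^\bL$ be such that every $x\notin\fB$ is good for $z$ and satisfies $|z'_x-z_x|\le\tau\sqrt n/10$. Let $z''_x=e^{iqx_1}z'_x$, with $q=2\pi m/L_1$ and $|q|\le\pi/8$. Then $w(z)$ and $w(z'')$ are defined, and $w(z'')=w(z)+m$.
\end{lemma}

\begin{proof}
Choose $\phi_x\equiv\arg z'_x-\arg z_x$ modulo $2\pi$, with $|\phi_x|\le\pi/16$ for $x\notin\fB$. Then
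\[ \alpha''=\alpha+d\phi+q\,dx_1+2\pi k \]
for an integer $1$-cochain $k$. On edges that do not touch $\fB$ we have $k=0$ and $|\alpha|,|\alpha''|\le3\pi/8$. Hence $\sigma$ and $\sigma''$ vanish on plaquettes that do not touch $\fB$. No cube touches two clusters. Every vortex ring is thus attached to a single cluster, and it has diameter at most $L/8+2\le L/4$.

For a cluster $\fK$, let $\sigma_\fK,\sigma''_\fK,k_\fK$ be the restrictions to the cells touching $\fK$. Then $\sigma''_\fK-\sigma_\fK=dk_\fK$. So $k[\sigma''_\fK]-k[\sigma_\fK]$ and $k_\fK$ have the same sum along $\gamma$. Since $k=\sum_\fK k_\fK$, the contribution of $k$ to (\ref{eq:w}) cancels, and $q\,dx_1$ contributes $m$.
\end{proof}

\section{Local Bounds in Terms of the Free Energy}\label{sec:local}

For $\beta\in[2,\infty]$, let $F_\beta(H)=-\beta^{-1}\log\tr e^{-\beta H}$, with $F_\infty(H)=E_0$. For a finite state $\omega$ with von Neumann entropy $S(\omega)$, the excess free energy is
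\[ I(\omega)=\langle H\rangle_\omega-\beta^{-1}S(\omega)-F_\beta(H)\ge0. \]
All estimates in this section are uniform in $\beta\in[2,\infty]$.

For $x\in\bL$, let $B'_x\subset B_x\subset B_x^+$ be the open Euclidean balls of radii $5$, $6$ and $7$ around $x$. We define the local energy
\[ \cE_x=\int_{B_x^+}\nabla a_y^*\nabla a_y\,dy+\int_{B_x^+}dy\int dy'\,V_n(y-y')a_y^*a_{y'}^*a_{y'}a_y+\frac1n\cN(B_x^+)^2 . \]
Note that $\cN(B_x^+)\le\cE_x+n$.

\begin{prop}\label{prop:apriori}
There is $C_0\ge1$ such that, for all $\Gamma\subset\bL$ and all finite states $\omega$,
\[ \sum_{x\in\Gamma}\langle\cE_x\rangle_\omega\le C_0\big(I(\omega)+n|\Gamma|\big). \]
\end{prop}

\begin{proof}
Let $\Gamma\neq\emptyset$. Set $\chi(y)=c_0\sum_x\exp(-(1+|y-x|^2)^{1/2})$, where $x$ runs over all lifts to $\bZ^3$ of the points of $\Gamma$. We fix $c_0>0$ so that $\chi\le1/2$ for every $\Gamma$. With $D(y)$ the Euclidean distance from $y$ to $\Gamma$, we have
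\[ |\nabla\chi|\le\chi,\qquad|\Delta\chi|\le C\chi,\qquad\int\chi(1+D)^2\le C|\Gamma|. \]
Let $r=1-\chi$ and $s=(1-r^2)^{1/2}$. Then $\chi\le s^2\le2\chi$ and $|\nabla s|\le s$.

We remove particles near $\Gamma$ by localization in Fock space; see \cite{Le}. The second quantization of the isometry $\psi\mapsto r\psi\oplus s\psi$ maps $\omega$ to a state on $\cF\otimes\cF$, with marginals $\omega_1$ and $\omega_2$. Expectations of normally ordered monomials in these marginals are obtained by replacing $a_y$ with $r(y)a_y$ and with $s(y)a_y$, respectively. Since $S(\omega)\le S(\omega_1)+S(\omega_2)$ and $I(\omega_1)\ge0$,
\begin{equation}\label{eq:loss}
I(\omega)\ge\langle H\rangle_\omega-\langle H\rangle_{\omega_1}-S(\omega_2).
\end{equation}
Let
\[ T=\int\chi(y)\nabla a_y^*\nabla a_y\,dy+\frac12\iint\chi(y)V_n(y-y')a_y^*a_{y'}^*a_{y'}a_y\,dy\,dy'. \]
We use $\int|\nabla(r\psi)|^2=\int r^2|\nabla\psi|^2-\int r\Delta r\,|\psi|^2$ and $1-r(y)^2r(y')^2\ge\chi(y)$. They give
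\[ \langle H\rangle_\omega-\langle H\rangle_{\omega_1}\ge\langle T\rangle_\omega-C\int\chi\,\langle a_y^*a_y\rangle_\omega\,dy. \]
To bound the entropy, let $h=\delta(-\Delta+1+D)$, with a small constant $\delta>0$. By the Golden-Thompson inequality, $\log\tr e^{-d\Gamma(h)}\le C\tr e^{-h}\le C\int e^{-\delta D}\le C|\Gamma|$. The Gibbs variational principle therefore implies
\[ S(\omega_2)\le\langle d\Gamma(h)\rangle_{\omega_2}+C|\Gamma|\le\frac12\langle T\rangle_\omega+C\int\chi(1+D)\langle a_y^*a_y\rangle_\omega\,dy+C|\Gamma|. \]
Now divide $\Lambda$ into unit cubes $\Box$, and let $\chi_\Box,D_\Box$ be the values at their centres. Lemma \ref{lm:stab} gives $T\ge c\sum_\Box\chi_\Box(\cN(\Box)^2-1)/n$. Moreover, for any $\delta'>0$,
\[ \int\chi(1+D)a_y^*a_y\,dy\le\frac{\delta'}n\sum_\Box\chi_\Box\cN(\Box)^2+\frac{Cn}{\delta'}\sum_\Box\chi_\Box(1+D_\Box)^2. \]
For small $\delta'$, (\ref{eq:loss}) yields
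\[ I(\omega)+Cn|\Gamma|\ge c\,\Big\langle T+n^{-1}\sum_\Box\chi_\Box\cN(\Box)^2\Big\rangle_\omega. \]
The operator on the right dominates a multiple of $\sum_{x\in\Gamma}\cE_x$.
\end{proof}

Take $\Gamma=\bL$ and let $Y=\cN^2/(C_0n|\Lambda|)$. Then $\langle Y\rangle_\omega\le I(\omega)+n|\Lambda|$. As $Y$ commutes with $H$, the variational principle gives $\langle e^{\beta Y}\rangle_{\rho_\beta}\le e^{\beta n|\Lambda|}$, and also $Y\le H-E_0+n|\Lambda|$. With Jensen's inequality, we get $\langle e^Y\rangle_\omega\le e^{\kappa+n|\Lambda|}$ for every $\kappa$-admissible $\omega$. In particular,
\begin{equation}\label{eq:mom}
\langle(\cN+1)^6\rangle_\omega\le C(n|\Lambda|)^6\qquad\text{if }\kappa\le n|\Lambda|.
\end{equation}
Conversely, a constant coherent state shows that $F_\beta(H)\le E_0\le-n|\Lambda|/(8V_0)$. Since $H\ge d\Gamma(1-\Delta)-5\cN/2$, the mean number of particles in equilibrium is at least $cn|\Lambda|$, as claimed in the introduction.

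We now introduce the second class of competitors. For a smooth real vector field $A$, let $H_A$ be obtained from $H$ by replacing $\nabla$ with $\nabla-iA$. By the Feynman-Kac-It\^o formula, the kernel of $e^{-\beta H_A}$ is bounded in modulus by that of $e^{-\beta H}$. In the bosonic trace, all permutations enter with a positive sign. Hence \cite{Si1}
\begin{equation}\label{eq:dia} F_\beta(H_A)\ge F_\beta(H),\qquad\beta\in[2,\infty]. \end{equation}
For smooth $\ph$, let $\cW_\ph$ be the Weyl operator with $\cW_\ph^*a_y\cW_\ph=a_y+\sqrt n\ph(y)$, and set
\[ \cC_\omega(A,\ph)=n^{-1}\big\langle\cW_\ph^*H_A\cW_\ph-H\big\rangle_\omega . \]
Conjugation with $\cW_\ph$ preserves the entropy. By (\ref{eq:dia}), we thus have $n\,\cC_\omega(A,\ph)\ge-I(\omega)$. We define the gain at $x$ as
\[ G_x(\omega)=-\inf\big\{\cC_\omega(A,\ph):A,\ph\text{ smooth and compactly supported in }B_x\big\}\ge0. \]
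We call $\Gamma\subset\bL$ \emph{sparse} if its points have mutual distances at least $20$. In this case, $\cC_\omega$ is additive over modifications in the balls $B_x$, $x\in\Gamma$. Therefore
\begin{equation}\label{eq:gain}
n\sum_{x\in\Gamma}G_x(\omega)\le I(\omega).
\end{equation}

Fix an orthonormal basis $(e_j)_{j\ge1}$ of $L^2(B_0)$ that consists of functions in $C_c^\infty(B_0)$. We choose its first seven elements to be $f_0$ and the $f_y$ at the six neighbours of $0$. For $\zeta\in\bC^J$, $J\ge7$, let $\cN_{x,\zeta}$ be the operator $\cN_\zeta$ for the translates of $e_1,\dots,e_J$ to $x$. We say that $\zeta$ is bad if the first seven components of $\sqrt n\zeta$ make the central site bad. This condition does not depend on $n$. The next lemma says that a defect always produces a gain.

\begin{lemma}\label{lm:local}
For every $\vartheta\in(0,\pi/8]$ there are $\tau\in(0,1)$, $J\ge7$ and $n_0$ with the following property. If $n\ge n_0$ and $\zeta\in\bC^J$ is bad, then no finite state $\omega$ satisfies
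\[ \langle\cE_x\rangle_\omega\le8C_0n,\qquad\langle\cN_{x,\zeta}\rangle_\omega\le\tau n,\qquad G_x(\omega)\le\tau. \]
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\tau\to0$ and $J,n\to\infty$, along which $\Lambda$ and $W$ may vary. We take $x=0$, write $B=B_0$ and $B'=B'_0$, and mostly omit the index of the sequence.

{\it Step 1: the field has a classical limit.} We regard $\Phi=\omega^{1/2}$ as a unit vector in the space of Hilbert-Schmidt operators, and we set
\[ \bu(y)=n^{-1/2}a_y\Phi,\qquad v(y)=\langle\Phi,\bu(y)\rangle,\qquad\br(y)=\bu(y)-v(y)\Phi. \]
By the bound on $\cE_0$, the functions $\bu,v,\br$ are bounded in $H^1(B)$. Since $\br(y)\perp\Phi$,
\begin{equation}\label{eq:var}
\sum_{j\le J}\Big(|\langle e_j,v\rangle-\zeta_j|^2+\Big\|\int\bar e_j\br\Big\|^2\Big)=n^{-1}\langle\cN_{0,\zeta}\rangle_\omega\to0.
\end{equation}
Let $\Pi_J$ be the projection onto $e_1,\dots,e_J$. By Rellich's theorem, the norm of $1-\Pi_J:H^1(B)\to L^2(B)$ tends to zero. The same norm bound holds for functions with values in a Hilbert space. Hence $\br\to0$ in $L^2(B)$. Along a subsequence, $v$ converges to some $u$, weakly in $H^1(B)$ and strongly in $L^2(B)$.

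{\it Step 2: an inequality for $u$.} Let $\ph,A_0,\dots,A_3$ be smooth and compactly supported in $B$, and let $\bu_k=\bu+i^k\ph\Phi$. When we average $\cC_\omega(A_k,i^k\ph)$ over $k=0,\dots,3$, all terms that are independent of $A_k$ and carry a factor $i^{\pm k}$ or $i^{\pm2k}$ cancel. We obtain
\[\begin{split}
\frac14\sum_k\cC_\omega(A_k,i^k\ph)={}&\frac14\sum_k\int\big(|A_k|^2\|\bu_k\|^2-2A_k\cdot\im\langle\bu_k,\nabla\bu_k\rangle\big)+\int\big(|\nabla\ph|^2+(W-1)|\ph|^2\big)\\
&+\frac n2\iint V_n(y-y')\big(\|\ph(y)\bu(y')+\ph(y')\bu(y)\|^2+|\ph(y)\ph(y')|^2\big)dy\,dy'.
\end{split}\]
The left side is at least $-\tau$. We use $W\le1/2$ and pass to the limit with Step 1. With $j[\psi]=\im(\bar\psi\nabla\psi)$ and $u_k=u+i^k\ph$, we find
\begin{equation}\label{eq:class}
\begin{split}
\frac14\sum_k\int\big(2A_k\cdot j[u_k]-|A_k|^2|u_k|^2\big)\le{}&\int\Big(|\nabla\ph|^2-\frac12|\ph|^2+\frac{V_0}2|\ph|^4\Big)\\
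&+2V_0\|\ph\|_\infty^2\int_{\operatorname{supp}\ph}|u|^2.
\end{split}
\end{equation}

{\it Step 3: $u$ has no defect.} Taking $\ph=0$ and small $A_k$, we see that $j[u]=0$ on $B$. Moreover, $u$ does not vanish identically on $B'$. Indeed, the lowest Dirichlet eigenvalue of $B'$ is $\pi^2/25<1/2$. If $u=0$ on $B'$, a suitable small $\ph$ supported in $B'$ would violate (\ref{eq:class}) with $A_k=0$.

Next, fix $\eta\in C_c^\infty(B)$ with $\eta=1$ on $B'$, and take $\ph=s\eta$ with $0<s\le1$. The right side of (\ref{eq:class}) is at most $Cs^2$. On $B'$ we have $|u_k|\le|u|+s$ and $j[u_k]=s\im(i^{-k}\nabla u)$, so that $\frac14\sum_k|j[u_k]|^2=\frac12s^2|\nabla u|^2$. We optimize over $A_k$ supported in $B'$ and divide by $s^2$. This gives
\begin{equation}\label{eq:log}
\int_{B'}\frac{|\nabla u|^2}{(|u|+s)^2}\le C\qquad\text{for all }0<s\le1,
\end{equation}
an analogue of Moser's logarithmic estimate \cite{Mo}. On a set of positive measure, $|u|$ is bounded above and below. By (\ref{eq:log}) and Poincar\'e's inequality, $\log(|u|+s)$ is therefore bounded in $L^2(B')$ as $s\to0$. Hence $u\ne0$ almost everywhere on $B'$.

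Again by (\ref{eq:log}), the functions $u/(|u|+s)$ are bounded in $H^1(B')$, and their current $j$ vanishes. Their limit $u/|u|$ thus belongs to $H^1(B')$, has modulus one, and has zero current. So it is constant.

Since $f\ge0$, the seven numbers $\langle e_j,u\rangle$, $j\le7$, are non-zero and have the same phase. By (\ref{eq:var}), they are the limits of the $\zeta_j$. As $\tau\to0$, the vector $\zeta$ is eventually not bad, which is a contradiction.
\end{proof}

From now on, $\tau$ and $J$ have the values given by Lemma \ref{lm:local}.

\begin{prop}\label{prop:barrier}
Let $\Gamma$ be sparse, let $\zeta_x\in\bC^J$ be bad for every $x\in\Gamma$, and let $\cN_\zeta=\sum_{x\in\Gamma}\cN_{x,\zeta_x}$. Then every finite state satisfies
\[ I(\omega)+\langle\cN_\zeta\rangle_\omega\ge\frac\tau4\,n|\Gamma|. \]
\end{prop}

\begin{proof}
Suppose that the inequality fails. By Proposition \ref{prop:apriori} and (\ref{eq:gain}), each of the three conditions in Lemma \ref{lm:local} is then violated by at most $|\Gamma|/4$ sites. Some site satisfies all three, which is impossible.
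\end{proof}

\section{Bounds on the Probability of Defects}\label{sec:prob}

In the next lemma, $\Gamma$ is sparse. For each $x\in\Gamma$ we are given at most $K$ orthonormal functions $e_j^x\in C_c^\infty(B_x)$, with $C^1$-norms at most $K$, and a vector $\zeta_x$ with $|\zeta_x|\le K$. The operator $\cN_\zeta$ refers to the union of these families, and $\cN_0$ is the case $\zeta=0$.

\begin{lemma}\label{lm:exp}
Let $X=-\cN_\zeta$ or $X=\cN_0$. Suppose that $\langle X\rangle_\omega\le X_0+C_0I(\omega)$ for all finite states and all $\beta\in[2,\infty]$. There are $\lambda_K,C_K>0$, depending only on $K$ and $V$, such that for $0<\lambda\le\lambda_K$ and every $\kappa$-admissible $\omega$,
\[ \big\langle e^{2\lambda X}\big\rangle_\omega\le\exp\big(2\kappa+2\lambda X_0+C_K\lambda^2n|\Gamma|\big). \]
\end{lemma}

\begin{proof}
In this proof, constants may depend on $K$. If $X=\cN_0$, then $X$ commutes with $\cN$. In that case we work on subspaces with a fixed number of particles, on which $X$ is bounded.

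{\it Step 1: conjugation of $H$.} Write $a_y=a_y^\perp+d_y$, with
\[ d_y=\sum_{x,j}e_j^x(y)\big(a(e_j^x)-\sqrt n\zeta_{x,j}\big). \]
Then $a_y^\perp$ commutes with $\cN_\zeta$, and $d_y$ lowers $\cN_\zeta$ by one. Inserting this decomposition, we get $H=\sum_{|l|\le2}H_l$ in the sense of forms. Here $H_l$ changes $\cN_\zeta$ by $l$, and $H_{-l}=H_l^*$. For $y,y''\in B_x$ and a unit vector $\Phi$,
\[\begin{split}
\|d_y\Phi\|^2+\|\nabla d_y\Phi\|^2&\le C\langle\Phi,(\cN(B_x)+n)\Phi\rangle,\\
\|d_yd_{y''}\Phi\|^2+\int_{B_x^+}\sup_{y\in B_x}\|d_ya_{y'}\Phi\|^2dy'&\le C\langle\Phi,(\cN(B_x^+)^2+n^2)\Phi\rangle.
\end{split}\]
Every term in $H_l$, for $l\ne0$, contains a factor $d_y$ or its adjoint, and $d_y$ vanishes outside the balls $B_x$. Since $\int V_n=V_0/n$, the Cauchy-Schwarz inequality gives
\[ |\langle\Phi,H_l\Phi\rangle|\le C\langle\Phi,\cE_\Gamma\Phi\rangle\quad\text{for }l\neq0,\qquad\text{where }\cE_\Gamma=\sum_{x\in\Gamma}(\cE_x+n). \]
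The same bounds and the pull-through formula for $d_y$ show that $e^{sX}$ preserves the form domain. For $0\le s\le1$ and $\Phi=e^{sX}\psi$, we obtain
\begin{equation}\label{eq:conj}
\re\langle e^{2sX}\psi,H\psi\rangle=\sum_l\cosh(ls)\langle\Phi,H_l\Phi\rangle\ge\langle\Phi,(H-C_1s^2\cE_\Gamma)\Phi\rangle.
\end{equation}

{\it Step 2: singular values.} Let $H'=H-C_1\lambda^2\cE_\Gamma-\lambda X$. By Proposition \ref{prop:apriori} with $\beta=\infty$, this is a small form perturbation of $H$ if $\lambda$ is small. Let $E'_1\le E'_2\le\dots$ be its eigenvalues. By (\ref{eq:conj}), the function $y(s)=\|e^{s\lambda X}e^{-sH}\psi\|^2$ satisfies $y'\le-2E_1'y$ on $(0,1]$. Hence $\|e^{\lambda X}e^{-H}\|\le e^{-E_1'}$.

We repeat this argument on the $k$-th antisymmetric tensor power of $\cF$, applying (\ref{eq:conj}) in each factor (compare \cite{Co}). It shows that the product of the $k$ largest singular values of $e^{\lambda X}e^{-H}$ is at most $e^{-E'_1-\dots-E'_k}$, for every $k$. Such a bound on products implies the corresponding bound on sums of powers; see \cite[Chapter 1]{Si2}. In the Schatten norms, we get
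\[ \|e^{\lambda X}e^{-H}\|_\beta\le\|e^{-H'}\|_\beta=e^{-F_\beta(H')},\qquad\beta\in[2,\infty]. \]
By the variational principle, Proposition \ref{prop:apriori} and the assumption on $X$,
\[ F_\beta(H')-F_\beta(H)=\inf_\omega\big[I(\omega)-C_1\lambda^2\langle\cE_\Gamma\rangle_\omega-\lambda\langle X\rangle_\omega\big]\ge-\lambda X_0-C\lambda^2n|\Gamma|, \]
provided that $C_0(C_1\lambda^2+\lambda)\le1$. Therefore
\begin{equation}\label{eq:schatten}
\|e^{\lambda X}e^{-H}\|_\beta\le e^{\lambda X_0+C\lambda^2n|\Gamma|}\,\|e^{-H}\|_\beta .
\end{equation}

{\it Step 3: admissible states.} For a unit vector $\Psi$ in $\{H\le E_0+\kappa\}$, write $\Psi=e^{-H}e^H\Psi$ and use (\ref{eq:schatten}) with $\beta=\infty$. This proves the claim in case b). For $\beta<\infty$, H\"older's inequality gives
\[ \|e^{\lambda X}e^{-\beta H/2}\|_2\le\|e^{\lambda X}e^{-H}\|_\beta\,(\tr e^{-\beta H})^{1/2-1/\beta}. \]
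With (\ref{eq:schatten}), this proves the claim for $\rho_\beta$ with $\kappa=0$, and hence in case a).
\end{proof}

Let $z^x$ be the vector of outcomes for the modes $e_j^x$. By Proposition \ref{prop:apriori}, the lemma applies to $X=\cN_0$, with $X_0=(C_0+1)n|\Gamma|$. We use (\ref{eq:gauss}) with $1+s=e^{-2\lambda_K}$, and Markov's inequality. This gives a constant $K_1$, depending on $K$, such that every $\kappa$-admissible $\omega$ satisfies
\begin{equation}\label{eq:big}
\bP_\omega\big(|z^x|\ge K_1\sqrt n\text{ for all }x\in\Gamma\big)\le e^{2\kappa-n|\Gamma|}.
\end{equation}
We can now prove the Peierls estimate.

\begin{prop}\label{prop:peierls}
For every $\vartheta\in(0,\pi/8]$ there are $C,c>0$ such that, for $n\geq C$, every sparse $\Gamma$ and every $\kappa$-admissible $\omega$,
\[ \bP_\omega(\text{all sites of }\Gamma\text{ are bad})\le e^{2\kappa-cn|\Gamma|}. \]
\end{prop}

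\begin{proof}
By consistency, we may compute the probability with the translates of $e_1,\dots,e_J$ to the points of $\Gamma$. Let $K_1$ be the corresponding constant in (\ref{eq:big}), and let $\eta^2=\tau/32$. Choose a finite set $\mathcal Z$ of bad vectors with $|\zeta|\le K_1$, such that every bad vector with $|\zeta|\le K_1$ lies within distance $\eta$ of $\mathcal Z$.

Suppose that all sites of $\Gamma$ are bad. Then there is a set $\Gamma'\subset\Gamma$, with $|\Gamma'|\ge|\Gamma|/2$, such that one of the following holds:
\begin{itemize}
\item[i)] $|z^x|\ge K_1\sqrt n$ for all $x\in\Gamma'$;
\item[ii)] $|z^x-\sqrt n\zeta_x|\le\eta\sqrt n$ for all $x\in\Gamma'$, for some $\zeta\in\mathcal Z^{\Gamma'}$.
\end{itemize}
Case i) is covered by (\ref{eq:big}). In case ii), Proposition \ref{prop:barrier} allows us to apply Lemma \ref{lm:exp} on $\Gamma'$, with $X=-\cN_\zeta$ and $X_0=-\tau n|\Gamma'|/4$. For a small constant $\lambda\le1/2$, we get $\langle e^{-2\lambda\cN_\zeta}\rangle_\omega\le\exp(2\kappa-\lambda\tau n|\Gamma'|/4)$. We use (\ref{eq:gauss}) with $s=e^{2\lambda}-1\le4\lambda$. For given $\Gamma'$ and $\zeta$, the event in ii) then has probability at most
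\[ \exp\big(2\kappa+4\lambda\eta^2n|\Gamma'|-\lambda\tau n|\Gamma'|/4\big)=\exp\big(2\kappa-\lambda\tau n|\Gamma'|/8\big). \]
There are at most $(2|\mathcal Z|)^{|\Gamma|}$ choices of $\Gamma'$ and $\zeta$. For large $n$, this factor is absorbed in the exponential.
\end{proof}

We call $z\in\bC^\bL$ \emph{regular} if all clusters of its bad sites have diameter at most $L/8$. By Lemma \ref{lm:top}, $w$ is defined for regular $z$.

\begin{prop}\label{prop:reg}
There is $c_1\in(0,1)$ such that every $c_1nL$-admissible $\omega$ satisfies
\begin{align}
\bP_\omega(z\text{ is not regular})&\le|\Lambda|e^{-c_1nL},\label{eq:irr}\\
\big|\bP_{U_m\omega U_m^*}(w-m\in S)-\bP_\omega(w\in S)\big|&\le|\Lambda|e^{-c_1nL},\label{eq:boost}
\end{align}
for all $S\subset\bZ$ and $|m|\le c_1L_1$.
\end{prop}

\begin{proof}
Let $\fB\subset\bL$ be a random set such that $\bP(\Gamma\subset\fB)\le e^{2\kappa-cn|\Gamma|}$ for all sparse $\Gamma$. A cluster of diameter larger than $L/8$ contains a self-avoiding path with $p=\lfloor L/8\rfloor$ steps. There are at most $|\Lambda|26^p$ such paths, and each of them contains a sparse set with at least $p/40^3$ points. So $\fB$ has such a cluster with probability at most
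\[ |\Lambda|\,26^p\,e^{2\kappa-cnp/40^3}\le|\Lambda|e^{-c_1nL}, \]
if $\kappa\le c_1nL$ and $c_1$ is small. With Proposition \ref{prop:peierls}, this proves (\ref{eq:irr}).

To prove (\ref{eq:boost}), let $0<|q|\le1$ and $f'(y)=e^{-iqy_1}f(y)$. Write $f'=\xi f+\tilde\xi\tilde f$, with $\tilde f$ normalized and orthogonal to $f$. Then $|\xi-1|\le C|q|$ and $c|q|\le|\tilde\xi|\le C|q|$. Hence $\tilde f$ is supported in the unit cube and $\|\tilde f\|_{C^1}\le C$, uniformly in $q$. Let $(z,\tilde z)$ be the outcomes, in the state $\omega$, for the orthonormal family of all translates $f_x,\tilde f_x$. We have $U_m^*a(f_x)U_m=e^{iqx_1}a(f'_x)$. By consistency, the law $\bP_{U_m\omega U_m^*}$ is therefore that of
\[ z''_x=e^{iqx_1}z'_x,\qquad z'_x=\bar\xi z_x+\bar{\tilde\xi}\,\tilde z_x. \]
Let $\fB$ consist of the sites that are bad for $z$, together with those where $|z_x|^2+|\tilde z_x|^2\ge K_1^2n$. Here $K_1$ is the constant in (\ref{eq:big}) for the modes $f_x,\tilde f_x$. If $\Gamma\subset\fB$, at least half of the sites of $\Gamma$ are of the same kind. By Proposition \ref{prop:peierls} and (\ref{eq:big}), the first part of the proof applies to $\fB$.

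Outside $\fB$ we have $|z_x'-z_x|\le C|q|K_1\sqrt n\le\tau\sqrt n/10$, if $c_1$ is small. Lemma \ref{lm:top} then shows that $w(z'')=w(z)+m$, except on an event of probability at most $|\Lambda|e^{-c_1nL}$.
\end{proof}

\section{Bounds on the Change of Circulation}\label{sec:main}

For $S\subset\bZ$, let $g_S$ be the convolution of $1_{\{w\in S\}}$ with a product of radial mollifiers of radius $\tau\sqrt n/20$, one for each site. Then $0\le g_S\le1$, and $g_S$ is invariant under a common phase rotation. Its partial derivatives of order at most four are bounded by a constant. By Lemma \ref{lm:top} with $m=0$,
\begin{equation}\label{eq:const}
g_S\text{ is constant and equal to }1_{\{w\in S\}}\text{ near every regular }z.
\end{equation}
We set
\[ Q_S=Q(g_S),\qquad\eps=|\Lambda|^6e^{-c_1nL/5}. \]
The next lemma shows that, on admissible states, $Q_S$ is almost conserved and acts almost like a projection.

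\begin{lemma}\label{lm:Q}
If $\omega$ is $c_1nL$-admissible, then, in the Hilbert-Schmidt norm,
\[ \big\|[H,Q_S]\,\omega^{1/2}\big\|_2\le\eps,\qquad\big\|1_{\{w\notin S\}}(Z)\,\iota\,Q_S\,\omega^{1/2}\big\|_2\le\eps. \]
\end{lemma}

\begin{proof}
Identify $\bC^\bL$ with $\bR^{2|\Lambda|}$. For a plane wave $g(z)=e^{i\xi\cdot z}$, the operator $Q(g)$ is a multiple of a Weyl operator $\cW$. This operator shifts $a_y$ by a combination of the $f_x(y)$ that is linear in $\xi$. Thus
\[ [H,\cW]=(H-\cW H\cW^*)\cW=\sum_{1\le|\nu|\le4}(i\xi)^\nu T_\nu\cW, \]
where the $T_\nu$ do not depend on $\xi$. They are obtained from $H$ by replacing between one and four fields with functions $f_x$. Hence
\[ \|T_\nu^*\Phi\|\le C(1+\|V_n\|_2)\|(\cN+1)^{3/2}\Phi\|,\qquad\|V_n\|_2=n^{1/2}\|V\|_2. \]
Let $\Phi,\Psi\in D(H)$ have $N$ particles. We conclude that
\[ \langle H\Phi,Q(g)\Psi\rangle-\langle\Phi,Q(g)H\Psi\rangle=\sum_{1\le|\nu|\le4}\langle T_\nu^*\Phi,Q(\partial^\nu g)\Psi\rangle. \]
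This identity extends from plane waves to Schwartz functions by Fourier inversion. It then extends to $g=g_S$ by dominated convergence.

Let $E$ be the set of configurations that are not regular. By (\ref{eq:const}), $\|Q(\partial^\nu g_S)\Psi\|^2\le C\,\bP_\Psi(E)$. There are at most $C|\Lambda|^4$ terms in the sum, and $H$, $Q_S$ and $Q(1_E)$ commute with $\cN$. Therefore
\[ [H,Q_S]^*[H,Q_S]\le Cn|\Lambda|^8(\cN+1)^3Q(1_E). \]
With Cauchy-Schwarz, (\ref{eq:mom}) and (\ref{eq:irr}), we obtain
\[ \|[H,Q_S]\omega^{1/2}\|_2^2\le Cn^4|\Lambda|^{11}\,\bP_\omega(E)^{1/2}\le\eps^2. \]

For the second bound, we use $1-\iota\iota^*\le\sum_xb_x^*b_x$ and $b_x\,g_S(Z)\iota=(\partial_{z_x}g_S)(Z)\iota$. They give
\[ \big\|(g_S(Z)\iota-\iota Q_S)\,\omega^{1/2}\big\|_2^2\le C|\Lambda|\,\bP_\omega(E). \]
Since $1_{\{w\notin S\}}g_S$ vanishes outside $E$, the claim follows from (\ref{eq:irr}).
\end{proof}

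\begin{proof}[Proof of Theorem \ref{thm:cons}]
The bounds (\ref{eq:def}) and (\ref{eq:shift}) follow from Proposition \ref{prop:reg}. The state $\omega_t$ is admissible for every $t$, so that Lemma \ref{lm:Q} gives
\[ \big|\langle Q_S\rangle_{\omega_t}-\langle Q_S\rangle_\omega\big|\le\Big|\int_0^t\big\|[H,Q_S]\,\omega_s^{1/2}\big\|_2\,ds\Big|\le|t|\,\eps. \]
By (\ref{eq:const}) and (\ref{eq:irr}), $\langle Q_S\rangle_{\omega_t}$ differs from $\bP_{\omega_t}(w\in S)$ by at most $\eps/2$. This proves (\ref{eq:cons}), with $c=c_1/5$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $\kappa=c_1nL/20$ and $\rho=\rho_\beta$. We may assume that $|\Lambda|\le e^{\kappa/1000}$, because (\ref{eq:exist}) is otherwise trivial for $C\ge1000$ and $c\le c_1/20$. Then $\eps\le e^{-3\kappa}$. Note also that $\beta\le|\Lambda|$.

Let $p_j=\bP_\rho(w=j)$. We first show that every $j$ with $p_j\ge e^{-\kappa/4}$ gives rise to a long-lived state. With $Q=Q_{\{j\}}$, we have $\tr\rho Q^2\ge(\tr\rho Q)^2\ge(p_j-\eps)^2\ge p_j^2/4$. Therefore
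\[ \omega_j:=\frac{\rho^{1/2}Q^2\rho^{1/2}}{\tr\rho Q^2}\le\frac4{p_j^2}\,\rho\le e^\kappa\rho. \]
If $E_a,E_b$ are eigenvalues of $H$, the corresponding eigenvalues of $\rho$ satisfy
\[ |\rho_a^{1/2}-\rho_b^{1/2}|\le\frac\beta2|E_a-E_b|\max\{\rho_a,\rho_b\}^{1/2}. \]
Hence $\|[Q,\rho^{1/2}]\|_2\le\beta\|[H,Q]\rho^{1/2}\|_2\le\beta\eps$. With the second bound in Lemma \ref{lm:Q}, we find
\[ \bP_{\omega_j}(w\ne j)=\frac{\|1_{\{w\ne j\}}(Z)\iota\rho^{1/2}Q\|_2^2}{\tr\rho Q^2}\le e^\kappa(\beta+1)^2\eps^2\le e^{-\kappa}. \]
By (\ref{eq:cons}), the evolution of $\omega_j$ has circulation $j$ with the probability claimed in (\ref{eq:exist}).

It remains to find $2M+1$ consecutive integers with $p_j\ge e^{-\kappa/4}$. By (\ref{eq:wbd}) and (\ref{eq:irr}), there is $w_0$ with $p_{w_0}\ge1/(30|\Lambda|)$. Let $\omega=\omega_{w_0}$. Since $\omega\le(60|\Lambda|)^2\rho$, its relative entropy $S(\omega|\rho)=\beta I(\omega)$ is at most $2\log(60|\Lambda|)\le\kappa/100$.

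With the total momentum $\cP=d\Gamma(-i\partial_1)$, we have
\begin{equation}\label{eq:UHU}
U_m^*HU_m=H+2q\cP+q^2\cN.
\end{equation}
We add this identity for $m$ and for $-m$, and we use that relative entropies are non-negative. For $\omega'=U_m\omega U_m^*$ and $|m|\le M$, (\ref{eq:mom}) then gives
\[ S(\omega'|\rho)\le2S(\omega|\rho)+2\beta q^2\langle\cN\rangle_\omega\le\frac\kappa{50}+C\beta M^2\frac L{L_1}\,nL\le\frac\kappa{10}, \]
if $c$ is small enough. By (\ref{eq:boost}), $\bP_{\omega'}(w=w_0+m)\ge1/2$. Relative entropy decreases under the two-outcome measurement of this event. Thus
\[ \frac12\log\frac1{p_{w_0+m}}-\log2\le S(\omega'|\rho)\le\frac\kappa{10}, \]
which implies $p_{w_0+m}\ge e^{-\kappa/4}$. We set $\omega^{(m)}=\omega_{w_0+m}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gs}]
Let $\kappa=c_1nL/5$, and let $N\le Cn|\Lambda|$ be the number of particles in $\Psi_0$. If $c$ is small, then $q^2N\le\kappa/2$. By (\ref{eq:UHU}), $\|(H-E_0-q^2N)U_m\Psi_0\|=2|q|\|\cP\Psi_0\|$. Hence
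\begin{equation}\label{eq:tail}
\big\|1(H>E_0+\kappa)\,U_m\Psi_0\big\|\le4|q|\,\|\cP\Psi_0\|/\kappa.
\end{equation}
To bound $\|\cP\Psi_0\|$, we use (\ref{eq:dia}) with constant $A$. For all $N$-particle vectors $\Phi$ in the form domain, it gives
\begin{equation}\label{eq:PH}
\langle\Phi,\cP\Phi\rangle^2\le N\|\Phi\|^2\langle\Phi,(H-E_0)\Phi\rangle.
\end{equation}
Translations only affect $W$. Expanding the energy of $e^{is\cP}\Psi_0$ to second order in $s$, we therefore find
\[ \langle\cP\Psi_0,(H-E_0)\cP\Psi_0\rangle=\tfrac12\langle\Psi_0,d\Gamma(\partial_1^2W)\Psi_0\rangle. \]
We insert $\Phi=\Psi_0+s\cP\Psi_0$ in (\ref{eq:PH}) and let $s\to0$. This yields $8\|\cP\Psi_0\|^4\le N^2\|\partial_1^2W\|_\infty$. So (\ref{eq:tail}) is at most $C\|\partial_1^2W\|_\infty^{1/4}\kappa^{-1/2}$.

Up to an error of this size in norm, which does not grow in time, $U_m\Psi_0$ is a $\kappa$-admissible unit vector. The main estimate follows from (\ref{eq:cons}) for this vector and from (\ref{eq:shift}) for $\Psi_0$.

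Since $\Psi_0$ and $f$ are real, $\bP_{\Psi_0}$ is invariant under $z\mapsto\bar z$. Almost surely, this map reverses the sign of $w$. Finally, let $\Lambda$ be fixed. We apply Proposition \ref{prop:peierls} to single sites, with $\kappa=0$ and $\vartheta=\pi/L_1$. With probability at least $1-|\Lambda|e^{-c'n}$, where $c'>0$ depends on $L_1$, we have $|\alpha(e)|\le\pi/L_1$ on all edges. There are then no vortex rings, and $|w|\le1/2$. Hence $w=0$.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Al} L. Almeida. Topological sectors for Ginzburg-Landau energies. \emph{Rev. Mat. Iberoam.} {\bf 15} (1999).
\bibitem{BBM} N. Benedikter, C. Boccato, U. Morellini. Norm approximation with linear growth of error for bosonic dynamics in the mean-field regime. arXiv:2611.23493.
\bibitem{BDS} N. Benedikter, G. de Oliveira, B. Schlein. Quantitative derivation of the Gross-Pitaevskii equation. \emph{Comm. Pure Appl. Math.} {\bf 68} (2015).
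\bibitem{BCS} M. Biskup, L. Chayes, S. Starr. Quantum spin systems at positive temperature. \emph{Comm. Math. Phys.} {\bf 269} (2007).
\bibitem{BBCS} C. Boccato, C. Brennecke, S. Cenatiempo, B. Schlein. Bogoliubov theory in the Gross-Pitaevskii limit. \emph{Acta Math.} {\bf 222} (2019).
\bibitem{BS} C. Brennecke, B. Schlein. Gross-Pitaevskii dynamics for Bose-Einstein condensates. \emph{Anal. PDE} {\bf 12} (2019).
\bibitem{COS} C. Caraci, J. Oldenburg, B. Schlein. Quantum fluctuations of many-body dynamics around the Gross-Pitaevskii equation. arXiv:2308.11687.
\bibitem{Co} J. E. Cohen. Spectral inequalities for matrix exponentials. \emph{Linear Algebra Appl.} {\bf 111} (1988).
\bibitem{CT} J. M. Combes, L. Thomas. Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators. \emph{Comm. Math. Phys.} {\bf 34} (1973).
\bibitem{CDZ} H. D. Cornean, J. Derezi\'nski, P. Zi\'n. On the infimum of the energy-momentum spectrum of a homogeneous Bose gas. \emph{J. Math. Phys.} {\bf 50} (2009).
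\bibitem{DL} C. Dietze, J. Lee. Uniform in time convergence to Bose-Einstein condensation for a weakly interacting Bose gas with an external potential. In \emph{Quantum Mathematics II}, Springer, 2023.
\bibitem{ESY} L. Erd\H{o}s, B. Schlein, H.-T. Yau. Derivation of the Gross-Pitaevskii equation for the dynamics of Bose-Einstein condensate. \emph{Ann. of Math.} {\bf 172} (2010).
\bibitem{Fe} D. Ferretti. Locally uniform-in-time control for the effective dynamics of weakly interacting bosons in the iterated high-density thermodynamic limit. arXiv:2612.11427.
\bibitem{FK} D. Ferretti, K. Koskinen. Effective dynamics for weakly interacting bosons in an iterated high-density thermodynamic limit. arXiv:2510.00839.
\bibitem{Io} S. V. Iordanskii. Vortex ring formation in a superfluid. \emph{Sov. Phys. JETP} {\bf 21} (1965).
\bibitem{LF} J. S. Langer, M. E. Fisher. Intrinsic critical velocity of a superfluid. \emph{Phys. Rev. Lett.} {\bf 19} (1967).
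\bibitem{Leg} A. J. Leggett. Superfluidity. \emph{Rev. Mod. Phys.} {\bf 71} (1999).
\bibitem{Le} M. Lewin. Geometric methods for nonlinear many-body quantum systems. \emph{J. Funct. Anal.} {\bf 260} (2011).
\bibitem{LSY} E. H. Lieb, R. Seiringer, J. Yngvason. Superfluidity in dilute trapped Bose gases. \emph{Phys. Rev. B} {\bf 66} (2002).
\bibitem{LY} E. H. Lieb, J. Yngvason. Ground state energy of the low density Bose gas. \emph{Phys. Rev. Lett.} {\bf 80} (1998).
\bibitem{MP} D. Mitrouskas, P. Pickl. Exponential decay of the number of excitations in the weakly interacting Bose gas. Preprint (2023).
\bibitem{Mo} J. Moser. On Harnack's theorem for elliptic differential equations. \emph{Comm. Pure Appl. Math.} {\bf 14} (1961).
\bibitem{NR} P. T. Nam, S. Rademacher. Exponential bounds of the condensation for dilute Bose gases. Preprint (2023).
\bibitem{OA} OpenAI. Ground-state condensation in the dilute hard-sphere gas; A density-uniform condensate bound for dilute Bose gases; Bose-Einstein condensation at positive temperature in the dilute hard-sphere gas. Preprints (2026), github.com/openai/math.
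\bibitem{P} P. Pickl. Derivation of the time dependent Gross-Pitaevskii equation with external fields. \emph{Rev. Math. Phys.} {\bf 27} (2015).
\bibitem{RPBK} T. Rakovszky, B. Placke, N. P. Breuckmann, V. Khemani. Bottlenecks in quantum channels and finite temperature phases of matter. Preprint (2024).
\bibitem{RS} J. Rubinstein, P. Sternberg. Homotopy classification of minimizers of the Ginzburg-Landau energy and the existence of permanent currents. \emph{Comm. Math. Phys.} {\bf 179} (1996).
\bibitem{Ryu} C. Ryu et al. Observation of persistent flow of a Bose-Einstein condensate in a toroidal trap. \emph{Phys. Rev. Lett.} {\bf 99} (2007).
\bibitem{Se} R. Seiringer. The excitation spectrum for weakly interacting bosons. \emph{Comm. Math. Phys.} {\bf 306} (2011).
\bibitem{Si1} B. Simon. Universal diamagnetism of spinless Bose systems. \emph{Phys. Rev. Lett.} {\bf 36} (1976).
\bibitem{Si2} B. Simon. \emph{Trace Ideals and Their Applications}. Second edition, AMS, 2005.
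\bibitem{YL} C. Yin, A. Lucas. Eigenstate localization in a many-body quantum system. \emph{Phys. Rev. Lett.} {\bf 133} (2024).
\end{thebibliography}

\end{document}
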